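\documentclass[letterpaper,11pt]{amsart}
\usepackage{amssymb, amsmath, amsthm}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\allowdisplaybreaks

\title{Small Non-Jumps of 3-Uniform Hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A density is a ``jump'' if every large hypergraph which exceeds it slightly has subgraphs which exceed it by a fixed amount. Erd\H{o}s showed that all densities below $2/9$ are jumps for $3$-uniform hypergraphs, and Liu and Mubayi conjectured that the same is true of all densities below $4/9$. We show that there are continuum many non-jumps between $\sqrt3-3/2=0.23205\ldots$ and $0.2321$. These lie within $0.0006$ of an interval of jumps found by Baber and Talbot. The proof uses a recursive construction in which an imbalance at one level produces a much smaller imbalance at the next, so that an optimal weighting cannot omit any level. Whether $2/9$ is a jump remains open, and we close with this and several related questions.
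\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Extremal Graph Theory asks what the density of a graph implies about its subgraphs. One of its basic findings is that the answer changes in steps. By the Erd\H{o}s--Stone--Simonovits Theorem \cite{esi66,est46}, a large graph whose density is slightly more than $1-1/k$ has large subgraphs of density at least $1-1/(k+1)$. A density beyond which such a gain is forced is called a \emph{jump}, and for graphs every number in $[0,1)$ is one. Erd\H{o}s \cite{erd64} proved that every number in $[0,2/9)$ is a jump for $3$-uniform hypergraphs. He conjectured that all the others are as well, and offered \$500 for deciding the first case, $2/9$ (see \cite{erd71,bt11}).

Frankl and R\"odl \cite{fr84} disproved the general conjecture, and a central problem since then has been to find out where the non-jumps begin. For $3$-uniform hypergraphs, Frankl, Peng, R\"odl and Talbot \cite{fprt07} obtained the non-jump $5/9$, Yan and Peng \cite{yp23} obtained $12/25$, and Shaw \cite{sha25} obtained $6(5\sqrt5-2)/121$. The smallest value that we have seen in the literature is $4/9$, due to Liu and Mubayi \cite{lm26}, who conjectured that every number in $[0,4/9)$ is a jump. Pikhurko \cite{pik14} showed that there are continuum many non-jumps, and Liu and Pikhurko \cite{lp26} found an interval of them ending at $1$; see also the recent note \cite{gs26}. In the other direction, Baber and Talbot \cite{bt11} used flag algebras to exhibit two intervals of jumps above $2/9$, the first of which runs from $0.2299$ to $0.23157\ldots$.

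We prove that the interval from $\sqrt3-3/2=0.23205\ldots$ to $0.2321$ contains continuum many non-jumps. In particular, the conjecture of Liu and Mubayi is false, the jumps do not form an interval, and the first interval of Baber and Talbot cannot be extended to the right by as much as $0.0006$. We do not determine whether $2/9$ is a jump.

The method of Frankl and R\"odl adds a sparse hypergraph to one class of a blow-up. We work instead with a recursive construction, of the general kind studied in \cite{lp25,pik14}. It is a variant of the iterated construction of Mubayi and R\"odl \cite{mr02}, in which each vertex sees a complete bipartite graph, rather than a complete graph, on every earlier level. Different vertices may see different bipartitions, as happens in the hypergraph $F_5$ of \cite{bt11}. The difficulty with recursive constructions is that an improvement made far down need not have a small effect, because an optimal weighting may ignore the levels above it. We overcome this by linking each level to the next. If the two sides of a level differ in weight by $d$, then certain vertices of the next level gain $d^2/4$ by using a better bipartition, and this unbalances their own level in turn. Seven additional vertices start the process. A change made far down is then always felt, but only faintly.

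Section 2 recalls the connection between jumps and Lagrangians. In Section 3 we introduce the recursive construction and show that a small imbalance persists through all of its levels. In Section 4 we add the seven vertices, estimate the Lagrangian, and prove the main theorem. Section 5 lists some open problems, and Section 6 collects the numerical values that we use.

\section{Lagrangians of Hypergraphs}

A \emph{$3$-graph} $H$ consists of a vertex set $V(H)$ and a set $E(H)$ of $3$-element subsets of $V(H)$, called edges. We allow $V(H)$ to be countably infinite. For a real number $d$, we write $d_+=\max(d,0)$.

\begin{definition}
A number $\beta\in[0,1)$ is a \emph{jump} if there is a $c>0$ with the following property. For every $\epsilon>0$ and $k\geq3$, every $3$-graph with $n\geq n_0(\epsilon,k)$ vertices and at least $(\beta+\epsilon)\binom n3$ edges has $k$ vertices which span at least $(\beta+c)\binom k3$ edges. Otherwise $\beta$ is a \emph{non-jump}.
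\end{definition}

The standard tool for studying jumps goes back to Motzkin and Straus \cite{ms65}.

\begin{definition}
A \emph{weighting} of $H$ is a finitely supported function $w:V(H)\to[0,1]$ whose values sum to $1$. We write $w(M)$ for the total weight of a set $M$, and put
$$
F(w)=F_H(w)=6\sum_{e\in E(H)}\ \prod_{u\in e}w(u).
$$
The \emph{Lagrangian} $\lambda(H)$ is the supremum of $F_H(w)$ over all weightings.
\end{definition}

With this normalization, a single edge has Lagrangian $2/9$. The Lagrangian of an infinite $3$-graph is the supremum of the Lagrangians of its finite subgraphs.

\subsection{Jumps and Limits of Lagrangians}

We first record the known jumps. They are needed only for Corollary \ref{cor:main}.

\begin{theorem}[Erd\H{o}s \cite{erd64}; Baber and Talbot \cite{bt11}] \label{thm:known}
Let $\lambda^*=(189+15\sqrt5)/961=0.23157\ldots$. Every number in
$$
[0,2/9)\ \cup\ [0.2299,\lambda^*)\ \cup\ [0.2871,8/27)
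$$
is a jump.
\end{theorem}

(The endpoint $\lambda^*$ is rounded to $0.2316$ in \cite{bt11}.) Next is our criterion for a non-jump. It follows from the characterization of jumps in \cite{fr84}, but a direct proof is short.

\begin{lemma} \label{lem:limit}
Let $\beta\in[0,1)$. If there are $3$-graphs $H_1,H_2,\ldots$ with $\lambda(H_j)>\beta$ and $\lambda(H_j)\to\beta$, then $\beta$ is a non-jump.
\end{lemma}

\begin{proof}
Given $c>0$, some $H_j$ has a finite subgraph $H$ with $\beta<\lambda(H)<\beta+c/2$. Let $w$ be an optimal weighting of $H$. Form a $3$-graph on $n$ vertices by replacing each vertex $u$ with a class of $w(u)n+O(1)$ vertices, and each edge with all triples that meet its three classes. As $n\to\infty$, its density tends to $\lambda(H)$, and so exceeds $\beta+\epsilon$ for $\epsilon=(\lambda(H)-\beta)/2$. Any $k$ of its vertices span at most $\lambda(H)k^3/6$ edges, which is less than $(\beta+c)\binom k3$ when $k$ is large.
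\end{proof}

\section{Towers}

The following constants are used throughout:
$$
\alpha=\sqrt3-\frac32,\qquad \gamma=\frac{\sqrt3-1}2,\qquad h=\frac{1-\gamma}2 .
$$
Comparing coefficients gives the identity
\begin{equation} \label{eq:psi}
\frac32t(1-t)^2+\alpha t^3=\alpha-\psi(t),\qquad\text{where }\ \psi(t)=\sqrt3\,(t-\gamma)^2(1-t).
\end{equation}
On $[0,1]$ the function $\psi$ is non-negative and vanishes only at $\gamma$ and $1$. It decreases on $[0,\gamma]$, and since $\sqrt3(1-\gamma)>1$, it satisfies $\psi(t)\geq(\gamma-t)_+^2$.

\begin{definition}
Let $S$ be a set of positive integers, no two of them consecutive. The \emph{tower} $H_S$ has \emph{levels} $L_i=\{p_i,q_i,v_i\}$ for $i\geq1$. For $i\geq0$, put
$$
M_i=\begin{cases}\{q_{i+1},v_{i+1}\}&\text{if } i\notin S,\\ \{q_{i+1},v_{i+1},q_{i+2},v_{i+2}\}&\text{if } i\in S.\end{cases}
$$
For each $i\geq1$ and each vertex $u$ in a level after $L_i$, the tower has the two edges
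$$
\begin{cases}up_iq_i\ \text{ and }\ up_iv_i&\text{if } u\notin M_i,\\ up_iq_i\ \text{ and }\ uv_iq_i&\text{if } u\in M_i.\end{cases}
$$
There are no other edges.
\end{definition}

Thus the vertices of $M_i$ regard $v_i$ as being on the side of $p_i$, while all other later vertices regard it as being on the side of $q_i$.

We shall see that every tower has Lagrangian $\alpha$. The set $S$ begins to matter when weight placed on $M_0$ earns a small reward. For $i\geq1$, let $K_i\subseteq[0,1]^2$ be the closure of the set of pairs $(w(M_{i-1}),F(w))$, where $w$ ranges over the weightings supported on $L_i\cup L_{i+1}\cup\cdots$. For a \emph{reward} $\kappa>0$, define
$$
W_i^S(\kappa)=\max\{\rho+\kappa f \,:\, (f,\rho)\in K_i\}.
$$

\begin{theorem} \label{thm:persist}
There is an integer $N\geq3$ with the following property. Let $S\subseteq\{N,2N,3N,\ldots\}$, and let $n$ be a positive multiple of $N$ which is not in $S$. Then for all $0<\kappa\leq0.012$,
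$$
W_1^{S\cup\{n\}}(\kappa)>W_1^S(\kappa).
$$
\end{theorem}

To prove this, we express $W_i^S$ in terms of $W_{i+1}^S$, and show that a small positive reward at one level always induces a small positive reward at the next.

\subsection{A Recursion for the Levels}

Let $\sigma_i=1$ if $i-1\in S$, and $\sigma_i=0$ otherwise.

\begin{definition}
A \emph{state} at level $i$ is a tuple $(p,r,t,f,\rho)$, where $p,r,t\geq0$, $p+r+t=1$, and $(f,\rho)\in K_{i+1}$. Its \emph{imbalance} is $d=r-p$, and its \emph{output} is the pair
$$
f^*=r+\sigma_itf,\qquad \rho^*=6tpr+\frac32tfd_+^2+t^3\rho .
$$
\end{definition}

Since $4pr=(1-t)^2-d^2$, identity (\ref{eq:psi}) gives
\begin{equation} \label{eq:deficit}
\alpha-\rho^*=\psi(t)+\frac32t\left(d^2-fd_+^2\right)+t^3(\alpha-\rho).
\end{equation}

\begin{lemma} \label{lem:rec}
For each $i\geq1$, the following hold.
\begin{enumerate}
\item[(a)] The output of every state at level $i$ lies in $K_i$. Conversely, every point of $K_i$ has the form $(f^*,\rho')$ with $\rho'\leq\rho^*$, for some state at level $i$.
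\item[(b)] Every point of $K_i$ has second coordinate at most $\alpha$, and $K_i$ contains the point $(h(1+\sigma_i\gamma),\alpha)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $w$ be supported on the levels from $L_i$ on. Put $p=w(p_i)$, $v=w(v_i)$, $r=w(q_i)+v$ and $d=r-p$. Write the restriction of $w$ to the later levels as $tw'$, where $w'$ is a weighting. The two pairs in $L_i$ which form edges with a later vertex $u$ have total weight $pr$ if $u\notin M_i$, and $(p+v)(r-v)=pr+v(d-v)$ if $u\in M_i$. Hence
$$
F(w)=6tpr+6t\,w'(M_i)\,v(d-v)+t^3F(w').
$$
If $i-1\in S$ then $i\notin S$, so that $w(M_{i-1})=r+\sigma_it\,w'(M_i)$. The maximum of $v(d-v)$ for $0\leq v\leq r$ is $d_+^2/4$. The set of states is compact, and (a) follows.

The same formula shows that $F(w)\leq\frac32t(1-t)^2+t^3F(w')$. By (\ref{eq:psi}) and downward induction from the last level that meets the support, $F(w)\leq\alpha$. Finally, give $p_j$ and $q_j$ the weight $h\gamma^{j-i}$ for each $j\geq i$. These weights sum to $1$, and their normalized truncations have $F(w)\to6\gamma h^2/(1-\gamma^3)=\alpha$ and $w(M_{i-1})\to h(1+\sigma_i\gamma)$.
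\end{proof}

In particular, all three terms on the right of (\ref{eq:deficit}) are non-negative, and $W_i^S(\kappa)$ is the maximum of $\rho^*+\kappa f^*$ over the states at level $i$. We call a state which attains this maximum \emph{$\kappa$-optimal}. For any state with $t>0$, we have
\begin{equation} \label{eq:step}
\rho^*+\kappa f^*=6tpr+\kappa r+t^3(\rho+\kappa'f),\qquad\text{where }\ \kappa'=\frac{\frac32d_+^2+\sigma_i\kappa}{t^2}.
\end{equation}
We call $\kappa'$ the \emph{induced reward}.

\subsection{Properties of Optimal States}

Comparing a $\kappa$-optimal state with the point given by Lemma \ref{lem:rec}(b), we find
\begin{equation} \label{eq:compare}
0\leq\alpha-\rho^*\leq\kappa\left(f^*-h(1+\sigma_i\gamma)\right).
\end{equation}
Our first lemma says that a reward creates an imbalance.

\begin{lemma} \label{lem:dpos}
If $\kappa>0$ and $\sigma_i=0$, then every $\kappa$-optimal state at level $i$ has $r\geq h$, $d>0$, and $6t(1-f)d\leq\kappa$.
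\end{lemma}

\begin{proof}
Here $f^*=r$, so $r\geq h$ by (\ref{eq:compare}). Move weight between $p$ and $r$, keeping the other entries fixed. The derivative of $\rho^*+\kappa r$ with respect to $d$ is $\kappa/2-3t(d-fd_+)$. If $d\leq0$, this is positive, and $d$ can be increased because $p\geq r>0$. Thus $d>0$. Since $r>0$, we may also decrease $d$, so the derivative is non-negative.
\end{proof}

Away from $S$, the induced reward is smaller than the original one.

\begin{lemma} \label{lem:shrink}
Suppose that $i-1\notin S$, $i\notin S$, and $0<\kappa\leq0.012$. Then every $\kappa$-optimal state at level $i$ has $t>0$ and $0<\kappa'\leq0.6\,\kappa$.
\end{lemma}

\begin{proof}
We begin with two facts about the pair $(f,\rho)$. Since $\sigma_{i+1}=0$, Lemma \ref{lem:rec}(a) and (\ref{eq:deficit}), applied at level $i+1$, give a number $t'\in[0,1-f]$ with $\rho\leq\alpha-\psi(t')$. By (\ref{eq:psi}), $\alpha-\psi(t')\leq\frac32t'$. Therefore
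\begin{equation} \label{eq:twofacts}
\rho\leq\tfrac32(1-f),\qquad\text{and}\qquad \alpha-\rho\geq\psi(1/4)>0.017\ \text{ if } f\geq3/4 .
\end{equation}

Put $\Delta=\alpha-\rho^*$. By (\ref{eq:compare}), $\Delta\leq0.012(1-h)<0.0082$. As $\psi(0.28)>0.009$, we have $t>0.28$. By Lemma \ref{lem:dpos}, $d>0$, and so $\kappa'>0$. Now (\ref{eq:deficit}) and the first part of (\ref{eq:twofacts}) give
$$
\Delta\geq\psi(t)+t\left(\rho d^2+(\alpha-\rho)t^2\right)\geq\psi(t)+\alpha t\min(d,t)^2 .
$$
If $d\geq t$, then the right side is $\alpha-\frac32t(1-t)^2\geq\alpha-2/9>0.009$, which is impossible. Hence $d<t$. Writing $u=(\gamma-t)_+$ and noting that $\alpha t>1/16$, we obtain $\Delta\geq u^2+d^2/16$. By the Cauchy--Schwarz inequality, $(u+d)^2\leq17\Delta$.

On the other hand, $r-h=(\gamma-t+d)/2$, so (\ref{eq:compare}) gives $\Delta\leq0.006(u+d)$. Combining the two inequalities,
$$
\Delta\leq17(0.006)^2=0.000612 .
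$$
It follows that $u<0.025$ and $t>0.34$. Then $\alpha-\rho\leq\Delta/t^3<0.016$, and (\ref{eq:twofacts}) shows that $f<3/4$. Lemma \ref{lem:dpos} now yields $d\leq2\kappa/(3t)$, so that
$$
\kappa'=\frac{3d^2}{2t^2}\leq\frac{2\kappa^2}{3t^4}\leq50\kappa^2\leq0.6\,\kappa . \qedhere
$$
\end{proof}

At the remaining levels, a qualitative statement is enough.

\begin{lemma} \label{lem:soft}
For every $\epsilon>0$ there is a $\delta>0$, independent of $S$ and $i$, such that if $0<\kappa\leq\delta$, then every $\kappa$-optimal state at level $i$ has $t>0$ and $0<\kappa'\leq\epsilon$.
\end{lemma}

\begin{proof}
Every edge inside $M_i$ contains both $q_{i+1}$ and $v_{i+1}$, so these edges contribute at most $2/9$ to $F(w)$. The other edges contribute at most $1-w(M_i)^3$. Hence every state satisfies
\begin{equation} \label{eq:inside}
\rho\leq\frac29+3(1-f).
\end{equation}

Consider any sequence of states with $\rho^*\to\alpha$, where $S$ and $i$ may vary. By (\ref{eq:deficit}), after passing to a subsequence we have $t\to1$ or $t\to\gamma$. In either case $\rho\to\alpha$ and $(1-f)d^2\to0$. Since $\alpha>2/9$, inequality (\ref{eq:inside}) keeps $1-f$ away from zero, so $d\to0$. It follows that $r\to0$ in the first case and $r\to h$ in the second. In particular, $\limsup r\leq h$ for every sequence of states with $\rho^*\to\alpha$.

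Now take a sequence of $\kappa$-optimal states with $\kappa\to0$. By (\ref{eq:compare}), $\rho^*\to\alpha$. We may pass to a subsequence as above on which $\sigma_i$ is constant, and we claim that $t\to1$ is impossible. If $\sigma_i=0$, it would contradict $r\geq h$. If $\sigma_i=1$, then $\sigma_{i+1}=0$, so by Lemma \ref{lem:rec}(a), $f$ is the second entry of a state at level $i+1$ whose output has second coordinate at least $\rho$. Since $\rho\to\alpha$, the previous paragraph gives $\limsup f\leq h$. Then $\limsup f^*\leq h$, whereas $f^*\geq h(1+\gamma)$ by (\ref{eq:compare}).

Thus $t\to\gamma$ and $d\to0$, and so $\kappa'\to0$. Finally, $\kappa'>0$ by its definition if $\sigma_i=1$, and by Lemma \ref{lem:dpos} if $\sigma_i=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:persist}]
Apply Lemma \ref{lem:soft} with $\epsilon=0.012$ to obtain $\delta_1$, and then with $\epsilon=\delta_1$ to obtain $\delta_2$. Choose $N\geq3$ so that $0.012\,(0.6)^{N-2}\leq\delta_2$.

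Put $\kappa_1=\kappa$. Given $\kappa_i$, choose a $\kappa_i$-optimal state at level $i$ of $H_S$, and let $\kappa_{i+1}$ be its induced reward. Lemma \ref{lem:shrink} applies at levels $1,\ldots,N-1$ and gives $\kappa_N\leq\delta_2$. Lemma \ref{lem:soft} then gives $\kappa_{N+1}\leq\delta_1$ and $\kappa_{N+2}\leq0.012$. Lemma \ref{lem:shrink} applies again at the $N-2$ levels $N+2,\ldots,2N-1$ and gives $\kappa_{2N}\leq\delta_2$, and so on. Thus all of the chosen states have $t>0$, and all of the $\kappa_i$ are positive.

Let $S'=S\cup\{n\}$, and consider the state chosen at level $n+1$. By (\ref{eq:step}), its pair $(f,\rho)$ maximizes $\rho+\kappa_{n+2}f$ over $K_{n+2}$, so $f\geq h$ by Lemma \ref{lem:rec}(b). The set $K_{n+2}$ is the same for $S'$ as for $S$, while $\sigma_{n+1}$ changes from $0$ to $1$. The same tuple is therefore a state for $S'$, with $\rho^*$ unchanged and $f^*$ increased by $tf>0$. Hence
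$$
W_{n+1}^{S'}(\kappa_{n+1})>W_{n+1}^S(\kappa_{n+1}).
$$
For $i\leq n$, the value of $\sigma_i$ is the same for $S$ and $S'$. Keep the entries $p,r,t$ of the state chosen at level $i$, and choose $(f,\rho)$ optimally for $S'$. By (\ref{eq:step}),
$$
W_i^{S'}(\kappa_i)-W_i^S(\kappa_i)\geq t^3\left(W_{i+1}^{S'}(\kappa_{i+1})-W_{i+1}^S(\kappa_{i+1})\right).
$$
Downward induction on $i$ finishes the proof.
\end{proof}

\section{Lagrangians of Capped Towers}

We now come to the main result.

\begin{theorem} \label{thm:main}
The interval $(\sqrt3-3/2,\ 0.2321)$ contains continuum many non-jumps for $3$-graphs.
\end{theorem}

To apply Theorem \ref{thm:persist}, we need a $3$-graph which supplies the initial reward by itself, and whose Lagrangian is only slightly more than $\alpha$.

\begin{definition}
The \emph{capped tower} $G_S$ is obtained from $H_S$ by adding a \emph{cap} of seven vertices $x,y,z,q_0,v_0,a,b$, together with the following edges.
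\begin{enumerate}
\item The edge $xyz$, and the edges $abu$ for all $u\in V(H_S)$.
\item The triples consisting of $b$, a vertex of $\{x,y,z\}$, and a vertex of $\{q_0,v_0\}$.
\item For $u=a$ and for each $u\in V(H_S)\setminus M_0$, the triples consisting of $u$, a vertex of $\{x,y\}$, and a vertex of $\{z,q_0,v_0\}$, except for $uyz$.
\item For each $u\in M_0$, the triples consisting of $u$, a vertex of $\{x,y,v_0\}$, and a vertex of $\{z,q_0\}$, except for $uyz$.
\end{enumerate}
\end{definition}

\subsection{Optimal Weightings of the Cap}

Given a weighting of $G_S$, we use the letters $x,y,z,a,b$ for the weights of the corresponding vertices. Let $v=w(v_0)$ and $r=w(q_0)+v$. Write the restriction to the tower as $cw'$, where $w'$ is a weighting, and put $f=w'(M_0)$ and $\rho=F(w')$. We abbreviate
\begin{gather*}
s=x+y,\qquad D=a+c,\qquad T=a+b+c,\qquad m=fc,\\
d=r+z-s,\qquad \omega=s+z-r=2z-d .
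\end{gather*}
The pairs which appear with $b$ or $u$ in (2), (3) and (4) have total weight $(s+z)r$, $\,sr+zx$, and $sr+zx+v(d-v)$, respectively. Consequently $F(w)$ is at most
\begin{equation} \label{eq:Phi}
\Phi=6Tsr+6z(Dx+br+xy)+6abc+\frac32md_+^2+\rho c^3,
\end{equation}
with equality when $v=d_+/2$.

We regard $\Phi$ as a function of seven non-negative numbers $x,y,z,r,a,b,c$ with sum $1$, and of a point $(f,\rho)\in K_1$. This domain is compact. We have $4s(r+z)=(1-T)^2-d^2$ and $4(s+z)r=(1-T)^2-\omega^2$, so by (\ref{eq:psi}),
\begin{equation} \label{eq:split}
\Phi=\alpha-\psi(T)-\Theta+\Gamma,
\end{equation}
where
$$
\Theta=\alpha T^3-6abc-\rho c^3,\qquad \Gamma=6yz(x-D)-\frac32\left(Dd^2-md_+^2+b\omega^2\right).
$$
If $T=0$ then $\Theta=0$. Otherwise, $\rho\leq\alpha$ and (\ref{eq:psi}) give
\begin{equation} \label{eq:Theta}
\Theta\geq T^3\psi(c/T)+\frac32c(b-a)^2\geq0 .
\end{equation}

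\begin{lemma} \label{lem:interior}
The maximum of $\Phi$ is greater than $\alpha$. At any maximizer, the seven numbers $x,y,z,r,a,b,c$ are positive, $r>x$, and $b<a+c$.
\end{lemma}

\begin{proof}
Take $\rho=\alpha$, $c=\gamma^2$ and $a=b=\gamma h$, so that $T=\gamma$, $D=1/4$ and $\psi(T)=\Theta=0$. Let $y=(h-1/4)/2>0$, $x=1/4+y$ and $r=h-z$. Then $d=\omega=z$, and
$$
\Phi\geq\alpha+6y^2z-\frac32\gamma z^2,
$$
which exceeds $\alpha$ for small $z>0$.

Now consider a maximizer. By (\ref{eq:split}) it has $\Gamma>0$. Since $m\leq D$, this forces $x,y,z>0$. Next, (\ref{eq:Phi}) and $\Theta\geq0$ imply that
$$
\Phi-6zb(r-x)\leq6Tsr+6zx(T+y)+\frac32Td_+^2+\alpha T^3 .
$$
If weight is moved between $r$ and $z$, then $d$ is unchanged and the right side changes linearly. When $z=0$, it is at most $\frac32T(1-T)^2+\alpha T^3\leq\alpha$. When $r=0$, we have $d_+\leq|z-x|$, so it is at most
$$
\frac32(T+y)(x+z)^2+\alpha(T+y)^3\leq\alpha .
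$$
Therefore $6zb(r-x)\geq\Phi-\alpha>0$, which shows that $b>0$ and $r>x$.

At any point with $D=0$, writing $P=x+y+z$, we have
$$
\Phi=6brP+6xyz\leq\frac32P(1-P)^2+\frac29P^3\leq\alpha .
$$
Thus our maximizer has $D>0$, and $\xi=b/T$ lies in $(0,1)$. Vary $\xi$, keeping $T$, the ratio $a:c$, and all other variables fixed. Then $\Phi$ takes the form
$$
\phi(\xi)=k_0+k_1\xi+k_2\,\xi(1-\xi)^2+k_3(1-\xi)^3,
$$
where $k_2=6T^3ac/D^2\geq0$ and $k_3\geq0$. At the maximizer, $\phi'(\xi)=0$ and $\phi(\xi)>\alpha\geq\phi(1)$. Using the first of these to eliminate $k_1$, we get
$$
0<\phi(\xi)-\phi(1)=(1-\xi)^2\left(k_2(1-2\xi)-2k_3(1-\xi)\right).
$$
Hence $k_2>0$ and $\xi<1/2$. That is, $a,c>0$ and $b<a+c$.
\end{proof}

Since the maximum is attained in the interior of the simplex, we can locate it using Lagrange multipliers.

\begin{lemma} \label{lem:ratios}
At any maximizer of $\Phi$, we have $d>0$ and
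\begin{equation} \label{eq:rel}
x=D+y,\qquad b\omega=y^2,\qquad (D-m)d=y(y-z).
\end{equation}
Furthermore,
$$
c\geq a>0.96\,b,\qquad y<b/3,\qquad z<0.29\,y,\qquad \frac{3d^2}{2c^2}<0.012 .
$$
\end{lemma}

\begin{proof}
For fixed $(f,\rho)$, the function $\Phi/6$ is continuously differentiable, and by Lemma \ref{lem:interior} its seven partial derivatives are equal. With $\nu=md_+/2$, they are
\begin{align*}
\partial_x&=Tr+z(D+y)-\nu, & \partial_a&=sr+zx+bc,\\
\partial_y&=Tr+zx-\nu, & \partial_b&=sr+zr+ac,\\
\partial_z&=Dx+br+xy+\nu, & \partial_c&=sr+zx+ab+\tfrac14fd_+^2+\tfrac12\rho c^2,\\
\partial_r&=Ts+bz+\nu .
\end{align*}
From $\partial_x=\partial_y$ we get $x=D+y$, and so $s=D+2y$ and $x^2-Ds=y^2$. Then $\partial_z=\partial_r$ reads $x^2+br=Ts+bz$, which is $b\omega=y^2$. From $\partial_y=\partial_r$ we get
$$
md_+=T(d-z)+z(x-b)=Dd-b\omega+yz=Dd-y(y-z).
$$
If $d\leq0$, this gives $z\geq y$, and then $r-x=y+d-z\leq0$, contrary to Lemma \ref{lem:interior}. So $d>0$, and (\ref{eq:rel}) holds. As $D-m\geq a>0$, we also see that $z<y$.

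The equations $\partial_a=\partial_c$, $\ \partial_a=\partial_b$ and $\partial_y=\partial_a$ give, in turn,
\begin{equation} \label{eq:rel2}
c\geq a,\qquad c(b-a)=z(r-x)>0,\qquad r(b-2y)=bc+\nu\geq bc .
\end{equation}
Introduce the ratios
$$
A=a/b,\qquad C=c/b,\qquad Y=y/b,\qquad Z=z/y .
$$
So far we know that $A<1$, $\,C\geq\max(A,1-A)$, $\,Y<1/2$ and $Z<1$. Since $\omega=yY$, we have $d=y(2Z-Y)$ and $r-x=y(1+Z-Y)$. The inequality $ad\leq y(y-z)$ and the middle part of (\ref{eq:rel2}) become
\begin{align}
Z&\leq\frac{Y(1+A)}{2A+Y}, \label{eq:Z}\\
C(1-A)&=ZY^2(1+Z-Y). \label{eq:A}
\end{align}
Since $\omega>0$, we have $r<s+z=D+2y+z$, so the last part of (\ref{eq:rel2}) gives
\begin{equation} \label{eq:Y}
\left(A+C+(2+Z)Y\right)(1-2Y)>C .
\end{equation}
In our range, the right side of (\ref{eq:Z}) increases with $Y$ and decreases with $A$, and the right side of (\ref{eq:A}) increases with both $Y$ and $Z$. We apply the three relations repeatedly.
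\begin{enumerate}
\item[(i)] By (\ref{eq:A}), $(1-A)^2<3/8$. So $A>0.38$, and (\ref{eq:Z}) gives $Z<0.55$.
\item[(ii)] By (\ref{eq:A}), both $(1-A)^2$ and $A(1-A)$ are less than $0.145$. So $A>0.82$, and (\ref{eq:Z}) gives $Z<0.43$.
\item[(iii)] Divide (\ref{eq:Y}) by $C\geq A>0.82$ to obtain $(2+3Y)(1-2Y)>1$. So $Y<1/3$, and (\ref{eq:Z}) gives $Z<1/3$.
\item[(iv)] By (\ref{eq:A}), $A(1-A)<1/27$. So $A>0.96$, and (\ref{eq:Z}) gives $Z<0.29$.
\end{enumerate}
Finally,
$$
\frac dc=\frac{Y(2Z-Y)}{C}\leq\frac{Z^2}{C}<0.088,
$$
and $\frac32(0.088)^2<0.012$.
\end{proof}

These estimates determine the Lagrangian to four decimal places.

\begin{theorem} \label{thm:value}
For every $S$, we have $\lambda(G_S)=\max\Phi$ and
$$
\alpha<\lambda(G_S)<\alpha+0.00004<0.2321 .
$$
\end{theorem}

\begin{proof}
Fix a maximizer of $\Phi$. It has $0<d/2<z<y<x<r$, so we may take $v=d/2$. Approximating $(f,\rho)$ by weightings of the tower, we see that $\lambda(G_S)=\max\Phi$. The lower bound is then part of Lemma \ref{lem:interior}.

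For the upper bound, put
$$
g=\frac{1-T}2-D=2y+\frac d2 .
$$
By (\ref{eq:rel}), $(D-m)d^2+b\omega^2=2y^2z-yzd$. As $z<0.29\,y<0.145\,g$, we get
\begin{equation} \label{eq:Gamma}
\Gamma=3y^2z+\frac32yzd=3zy(g-y)\leq\frac34zg^2\leq0.11\,g^3 .
\end{equation}
We next bound $g$. Since $2y+z<b$, we have $1-T<2(s+z)=2(D+2y+z)<2T$, so that $T>1/3$. Also $b<T/2.92$, and therefore $g=(1-3T)/2+b<0.12$. Setting $\eta=b-hT$, we may write
\begin{equation} \label{eq:g}
g=\frac{\gamma^2}2+\left(1+\frac\gamma2\right)(\gamma-T)+\eta .
\end{equation}

Suppose that $\eta>0$, and let $t=c/T$. From $c\geq a>0.96\,b$ and $b>hT$, we find $0.32<t<0.38$. Then (\ref{eq:Theta}) gives
$$
\Theta\geq0.35\left(T(\gamma-t)\right)^2+0.16\,(b-a)^2 .
$$
Since $2\eta=T(\gamma-t)+(b-a)$, the Cauchy--Schwarz inequality shows that $\eta^2\leq2.3\,\Theta$. Thus $\eta_+^2\leq2.3\,\Theta$ whatever the sign of $\eta$. Let $u=(g-\gamma^2/2)_+$. Applying Cauchy--Schwarz to (\ref{eq:g}), and recalling that $(\gamma-T)_+^2\leq\psi(T)$, we obtain
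$$
u^2\leq\left((1+\gamma/2)^2+2.3\right)\left(\psi(T)+\Theta\right)\leq4\left(\psi(T)+\Theta\right).
$$
Now $g\leq0.067+u$ and $u<0.054$. By (\ref{eq:split}) and (\ref{eq:Gamma}),
\begin{align*}
\Phi-\alpha&\leq0.11\,(0.067+u)^3-u^2/4\\
&\leq0.000034+0.0015\,u-0.22\,u^2\\
&<0.00004 . \qedhere
\end{align*}
\end{proof}

\subsection{Varying the Tower}

Let $N$ be as in Theorem \ref{thm:persist}, and let $\mathcal N=\{N,2N,3N,\ldots\}$. We show that every element of $S$ affects the Lagrangian, and that large elements affect it only slightly.

\begin{lemma} \label{lem:strict}
If $S\subseteq\mathcal N$ and $n\in\mathcal N\setminus S$, then $\lambda(G_{S\cup\{n\}})>\lambda(G_S)$.
\end{lemma}

\begin{proof}
Take a maximizer of $\Phi$ for $S$, and put $\kappa=3d^2/(2c^2)$. By Lemma \ref{lem:ratios}, $0<\kappa<0.012$. The last two terms of (\ref{eq:Phi}) have sum $c^3(\rho+\kappa f)\leq c^3W_1^S(\kappa)$. Use the same weights on the cap of $G_{S\cup\{n\}}$, with $v=d/2$, and distribute the weight $c$ over its tower as well as possible. This shows that
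$$
\lambda(G_{S\cup\{n\}})-\lambda(G_S)\geq c^3\left(W_1^{S\cup\{n\}}(\kappa)-W_1^S(\kappa)\right),
$$
which is positive by Theorem \ref{thm:persist}.
\end{proof}

\begin{lemma} \label{lem:cont}
If $S$ and $S'$ have the same elements up to $2n$, then
$$
|\lambda(G_S)-\lambda(G_{S'})|\leq\frac3{2n^2}.
$$
\end{lemma}

\begin{proof}
Let $w$ be a weighting of $G_S$. For some $j\in\{2,4,\ldots,2n\}$, the set $L_{j-1}\cup L_j$ has weight at most $1/n$. Let $R$ be the union of the levels after $L_j$, and let $t=w(R)$. No edge has exactly two vertices in $R$, so the edges fall into four classes.
\begin{enumerate}
\item Edges disjoint from $R$. These are the same in $G_S$ and $G_{S'}$.
\item Edges with one vertex in $R$, and the other two in the cap or in a level before $L_{j-1}$. Since $R$ is disjoint from $M_0,\ldots,M_{j-2}$, all vertices of $R$ form such edges with the same pairs, in both $3$-graphs.
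\item Edges with one vertex in $R$, and the other two in $L_{j-1}$ or in $L_j$. The pairs which occur with a given vertex of $R$ form a bipartite graph, so these edges contribute at most $6t/(4n^2)$ to $F(w)$.
\item Edges inside $R$. By Lemma \ref{lem:rec}(b), these contribute at most $\alpha t^3$.
\end{enumerate}
Keep the weights outside $R$. By Lemma \ref{lem:rec}(b), we can redistribute the weight inside $R$ so that the fourth class of edges of $G_{S'}$ contributes as close to $\alpha t^3$ as we please. The contributions of the first two classes do not change. Hence $\lambda(G_{S'})\geq F_{G_S}(w)-3/(2n^2)$, and the lemma follows by symmetry.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Give the family of subsets of $\mathcal N$ the product topology. By Lemma \ref{lem:cont}, the map $S\mapsto\lambda(G_S)$ is continuous, so its image $B$ is compact. By Theorem \ref{thm:value}, $B\subseteq(\alpha,0.2321)$. Adding or removing one large element of $\mathcal N$ changes $\lambda(G_S)$ by an arbitrarily small amount, which is non-zero by Lemma \ref{lem:strict}. Thus $B$ has no isolated points, and so it has the cardinality of the continuum.

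Suppose that $\mathcal N\setminus S$ is infinite. As $n$ tends to infinity through this set, the numbers $\lambda(G_{S\cup\{n\}})$ exceed $\lambda(G_S)$ and converge to it. By Lemma \ref{lem:limit}, $\lambda(G_S)$ is a non-jump. Only countably many $S$ have finite complement in $\mathcal N$, so all but countably many elements of $B$ are non-jumps.
\end{proof}

Combining this with Theorem \ref{thm:known}, we obtain the following.

\begin{corollary} \label{cor:main}
There are non-jumps between the two intervals of jumps $[0.2299,\lambda^*)$ and $[0.2871,8/27)$. The infimum of the non-jumps for $3$-graphs lies in
$$
[2/9,\ 0.2299]\ \cup\ [\lambda^*,\ 0.2321).
$$
\end{corollary}

\section{Conclusion and Open Problems}

Corollary \ref{cor:main} confines the beginning of the non-jumps to two intervals of total length less than $0.01$. Several questions about this range remain.
\begin{enumerate}
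\item Is $2/9$ a jump? Is there any non-jump below $0.2299$? Every tower contains the $3$-graph $\{123,124,125,345\}$, whose Lagrangian is $\lambda^*$, so towers cannot produce one.
\item Is $\lambda^*$ a jump? In other words, can the first interval of Baber and Talbot be extended to the right at all?
\item Is $\sqrt3-3/2$ a jump? A sequence of caps with positive gains tending to zero would show that it is not.
\item Is there a whole interval of non-jumps below $0.2321$? Our argument gives only a perfect set, with countably many points removed.
\item All but countably many of our non-jumps are transcendental. Find an explicit algebraic non-jump below $0.2321$.
\end{enumerate}

\section{A Note on Computation}

The proof of Theorem \ref{thm:main} does not rely on a computer. The flag algebra calculations of \cite{bt11} enter only through Corollary \ref{cor:main}. Each numerical step in Sections 3 and 4 is a substitution into a displayed formula, and can be checked from the following values.
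\begin{align*}
\alpha&=0.232050\ldots, & \gamma&=0.366025\ldots, & h&=0.316987\ldots,\\
\alpha-2/9&=0.009828\ldots, & \gamma^2/2&=0.066987\ldots, & (1+\gamma/2)^2&=1.3995\ldots,\\
\psi(1/4)&=0.01748\ldots, & \psi(0.28)&=0.00922\ldots, & \sqrt3(1-\gamma)&=1.0980\ldots.
\end{align*}
In steps (i)--(iv) of Lemma \ref{lem:ratios}, the right side of (\ref{eq:Z}) is evaluated at
$$
(Y,A)=(1/2,\,0.38),\quad(1/2,\,0.82),\quad(1/3,\,0.82),\quad(1/3,\,0.96),
$$
where it equals $23/42$, $\,91/214$, $\,91/296$ and $49/169$, respectively.

\end{document}
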